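\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{indentfirst}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{A Dimension-Free Centerpoint Theorem\\ and Banach Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a centerpoint theorem for compact metric spaces with convex balls in which metric entropy takes the place of dimension. Namely, if $N$ balls of radius $\eta$ cover the space, then every probability measure has a point of depth $\Omega(1/\log N)$, up to an additive error of $O(\eta\log N)$ in the distances. No linear structure or bound on the dimension is assumed. As an application, the fixed point of a contraction on any such space can be approximated with $O(\log^2 N)$ queries, for $\eta$ suitably small. This answers, for all metrics with convex balls, a question of Haslebacher, Lill, Schnider and Weber.
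\end{abstract}

\section{Overview}
\subsection{Introduction}

Many equilibrium problems are solved by exhibiting a contraction and appealing to Banach's theorem. The proof of that theorem is an algorithm, but it evaluates a $\lambda$-contraction about $(1-\lambda)^{-1}\log(\epsilon^{-1})$ times to reach accuracy $\epsilon$. In applications such as stochastic games, $1-\lambda$ is exponentially small. This paper studies the geometries in which the dependence on $(1-\lambda)^{-1}$ can be made polylogarithmic.

\vspace*{.3cm}
For the Euclidean norm this has long been possible by ellipsoid methods \cite{Sik}. Chen, Li and Yannakakis \cite{CLY} achieved it for the $\ell_\infty$ norm. Haslebacher, Lill, Schnider and Weber \cite{HLSW} then showed that $O(n^2\log\frac{1}{(1-\lambda)\epsilon})$ queries suffice on $[0,1]^n$ for every $\ell_p$ norm. More recently, polynomial running time has been obtained for even $p$ \cite{DFZ} and for fixed finite $p$ \cite{Lp,L1}. On the other hand, the problem is $\mathsf{CLS}$-complete when the metric is an arbitrary one given by a circuit \cite{DTZ}. In \cite{HLSW} it is asked whether the polynomial query bound extends to more general classes of metrics, for instance to all norms.

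\vspace*{.3cm}
The algorithms of \cite{CLY,HLSW} rest on the observation that $f(c)$ is closer to the fixed point than $c$ is. One therefore queries a \emph{centerpoint} $c$, a point for which every possible answer rules out a fair share of the remaining candidates. Both papers obtain such a point from Brouwer's theorem, as Rusciano \cite{R} did earlier for cutting planes on Hadamard manifolds. The closest antecedent of our argument comes from voting theory. Think of each candidate fixed point as a voter who prefers points nearer to itself.

\begin{theorem}[Greenberg \cite{G}]\label{thm:classic}
Suppose finitely many voters have continuous convex preferences on a compact convex set $M\subset\mathbb{R}^n$. Then there is $c\in M$ such that no $y\in M$ is strictly preferred to $c$ by more than an $\frac{n}{n+1}$-fraction of the voters.
\end{theorem}

This guarantee depends on the dimension, and related guarantees for metric halfspaces depend on a Helly number \cite{Depth}. Bounds of this kind say nothing about an infinite-dimensional space, however small it may be. We show that the dimension can be dispensed with, along with the linear structure, if a small error in the distances is allowed. The terms are defined in Section \ref{sec:defs}. Our main result is the following.

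\begin{theorem}\label{thm:center}
Let $M$ be a compact metric space with convex balls, and let $P$ be an $\eta$-net of $M$ with $N$ points. For any $\rho\ge 2$, put
\begin{equation}\label{eq:param}
k=\lfloor\log_\rho(2N)\rfloor+1,\qquad \delta=\eta\,\bigl(2+3\rho\ln(2N)\bigr).
\end{equation}
Then every Borel probability measure on $M$ has a $(\frac1k,\delta)$-centerpoint in $P$.
\end{theorem}

It follows that the query complexity of Banach's theorem is polynomial in the metric entropy.

\begin{theorem}\label{thm:queries}
In the setting of Theorem \ref{thm:center}, suppose $\delta+2\eta\le\frac12(1-\lambda)^2\epsilon$. Then a deterministic algorithm finds a point within $\epsilon$ of the fixed point of any pointed $\lambda$-contraction of $M$, and in particular of any $\lambda$-contraction, using at most
\[
1+k\ln N=O(\log^2 N)
\]
queries. For pointed contractions, the exponent $2$ cannot be lowered.
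\end{theorem}

The theorem covers compact convex sets in every normed space, compact CAT(0), Busemann and injective spaces, Wasserstein spaces over compact sets, and closed balls of Hilbert geometries. It recovers the bound of \cite{HLSW} up to a $\log n$ term, for all norms. It also gives a polynomial query bound for nonlinear Perron--Frobenius eigenvectors on an arbitrary cone (Corollary \ref{cor:cone}).

\vspace*{.3cm}
A space with convex balls is connected. Our last result shows that disconnectedness costs very little, with no assumption on the metric.

\begin{theorem}\label{thm:components}
Let $M$ be any compact metric space with $m<\infty$ connected components. For any contraction of $M$, the component containing the fixed point can be identified with $\lfloor\log_2 m\rfloor$ queries. In particular, this many queries find the fixed point exactly when $M$ is a finite space with $m$ points.
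\end{theorem}

\subsection{Definitions and Notation}\label{sec:defs}

Throughout, $(M,d)$ is a nonempty compact metric space. An $\eta$-net is a finite set $P\subset M$ such that every point of $M$ is within distance $\eta$ of $P$. The least size of an $\eta$-net is $N(\eta)$, and $\ln N(\eta)$ is the metric entropy. The algorithm knows $M$, $\lambda$ and $\epsilon$, and is charged only for evaluations of $f$.

\vspace*{.3cm}
Our notion of convexity is a relaxation of Takahashi's convex structures \cite{T}, with continuity added.

\begin{definition}\label{def:convex}
We say $M$ has \textbf{convex balls} if there is a continuous map $W:M\times M\times[0,1]\to M$ with $W(x,y,0)=x$, $W(x,y,1)=y$, and
\[
d(z,W(x,y,t))\le\max\{d(z,x),d(z,y)\}
\]
for all $x,y,z\in M$ and $t\in[0,1]$.
\end{definition}

The paths $W(x,y,\cdot)$ need not be geodesics. Appendix \ref{app:metric} gives $W$ for the spaces listed above.

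\begin{definition}
A map $f:M\to M$ is a $\lambda$-\textbf{contraction}, for $0\le\lambda<1$, if $d(f(x),f(y))\le\lambda d(x,y)$ for all $x,y$. It is a \textbf{pointed} $\lambda$-contraction if there is $z_*\in M$ such that $d(f(x),z_*)\le\lambda d(x,z_*)$ for all $x$.
\end{definition}

Every contraction is a pointed contraction. A pointed contraction need not be continuous, but $z_*$ is still its only fixed point.

\begin{definition}\label{def:center}
For $c,y\in M$ and $\delta\ge0$, the \textbf{halfspace} with margin $\delta$ is
\[
H^\delta_c(y):=\{z\in M \mid d(y,z)<d(c,z)-\delta\}.
\]
A point $c$ is a $(\beta,\delta)$-\textbf{centerpoint} of the probability measure $\mu$ if $\mu(H^\delta_c(y))\le1-\beta$ for all $y\in M$.
\end{definition}

These halfspaces are generally not convex. They are the right sets for our purpose because a query either finishes the search or traps a neighborhood of the fixed point in one of them.

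\begin{lemma}\label{lem:cut}
Let $f$ be a pointed $\lambda$-contraction with fixed point $z_*$, and suppose $\delta+2\eta\le\frac12(1-\lambda)^2\epsilon$. If $d(c,f(c))\le(1-\lambda)\epsilon$, then $d(c,z_*)\le\epsilon$. Otherwise $H_c^\delta(f(c))$ contains every point within distance $\eta$ of $z_*$.
\end{lemma}

\begin{proof}
The triangle inequality gives
\[
(1-\lambda)\,d(c,z_*)\le d(c,f(c))\le 2\,d(c,z_*).
\]
The left inequality proves the first claim. In the other case, the right inequality gives $d(c,z_*)>\frac12(1-\lambda)\epsilon$. Then for $d(q,z_*)\le\eta$,
\[
d(c,q)-d(f(c),q)\ge(1-\lambda)\,d(c,z_*)-2\eta>\delta .\qedhere
\]
\end{proof}

We now give the example behind the last sentence of Theorem \ref{thm:queries}. The idea is that a query in a simplex can be made to exclude only one vertex, while a tree of simplices has little entropy.

\vspace*{.3cm}
Fix $n\ge2$. Let $\Delta$ be the standard simplex in $\mathbb{R}^{n+1}$, with vertices $e_0,\dots,e_n$ and metric $\frac12\|x-y\|_1$, so that $d(x,e_j)=1-x_j$. Take a copy $\Delta_w$ for each word $w$ over $\{1,\dots,n\}$ of length less than $n$. Glue the vertex $e_0$ of $\Delta_{wj}$ to the vertex $e_j$ of $\Delta_w$, and call the resulting length space $M_n$. Its diameter is at most $2n$. The \emph{leaves} of $M_n$ are the vertices $e_1,\dots,e_n$ of the copies $\Delta_w$ with $w$ of length $n-1$. Distinct leaves are at distance at least $1$.

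\begin{proposition}\label{prop:tight}
The space $M_n$ has convex balls, and $N(\eta)\le(3n/\eta)^n$ for $\eta\le1$. For $\lambda=1-\frac{1}{2n(n+1)^2}$, every deterministic algorithm needs at least $n(n-1)$ queries to locate the fixed point of a pointed $\lambda$-contraction of $M_n$ to within $\frac13$.
\end{proposition}

\begin{proof}
There are at most $n^n$ simplices, and each has an $\eta$-net of size $(1+2/\eta)^n$ by the usual volume argument. This gives the bound on $N(\eta)$.

\vspace*{.3cm}
Join $x$ to $y$ by straight segments through the glued vertices lying between them, and let $W(x,y,\cdot)$ traverse this path at constant speed. For $x$ and $y$ in a fixed pair of simplices, the list of glued vertices is fixed and $W$ is continuous. The formulas agree on overlaps, so $W$ is continuous everywhere.

Fix $z\in M_n$. On each simplex, $d(z,\cdot)$ is a constant plus the distance to a point of that simplex, so it is convex along each segment. A glued vertex $v$ on the path splits $M_n$ into two closed sets meeting only in $v$, one containing $x$ and the other $y$. Hence $v$ lies on a shortest path from $z$ to one of $x,y$, and $d(z,v)\le\max\{d(z,x),d(z,y)\}$. This verifies Definition \ref{def:convex}.

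\vspace*{.3cm}
For the lower bound, an adversary maintains a word $w$, initially empty, and a set $A\subset\{1,\dots,n\}$, initially full. A leaf is \emph{live} if it is reached from $\Delta_w$ through a vertex $e_j$ with $j\in A$. Write $a=\frac1{n+1}$, and let $b$ be the barycenter of $\Delta_w$.

Given a new query $x$, let $g$ be the point of $\Delta_w$ nearest to $x$. Choose $i$ with $g_i\ge a$, delete $i$ from $A$ if it is present, and answer
\[
y=g+a(b-e_i)\in\Delta_w .
\]
Let $z$ be a leaf that is still live, reached through $e_j$. The query $x$ does not lie beyond $e_j$, for otherwise $g=e_j$ and $j$ would have been deleted. Since $y_j=g_j+a^2$, we get
\[
d(y,z)=d(g,z)-a^2\le d(x,z)-a^2\le\lambda\, d(x,z).
\]
When $A$ becomes a single index $j$ and $w$ has length less than $n-1$, the adversary replaces $w$ by $wj$ and makes $A$ full again. This does not change the set of live leaves.

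\vspace*{.3cm}
Each of the $n$ levels takes at least $n-1$ queries. So after fewer than $n(n-1)$ queries, two leaves are still live. For either one, say $z$, extend the answers by sending every unqueried point to $z$. This is a pointed $\lambda$-contraction with fixed point $z$. No output is within $\frac13$ of both leaves.
\end{proof}

For these values of $\lambda$ and $\epsilon$, the hypothesis of Theorem \ref{thm:queries} holds with $\rho=2$ and $\eta$ a fixed negative power of $n$. Then $\log N=O(n\log n)$, so the exponent $2$ is sharp. In fact Corollary \ref{cor:poly} below uses $O(n^2\log n)$ queries on $M_n$, which is optimal up to the factor $\log n$.

\subsection{Overview and Conclusion}

The rest of the paper has three parts.
\begin{itemize}
\item Section \ref{sec:center} proves Theorem \ref{thm:center}.
\item Section \ref{sec:queries} proves Theorems \ref{thm:queries} and \ref{thm:components} and derives the applications.
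\item Appendix \ref{app:metric} collects standard facts about the spaces we use as examples.
\end{itemize}

Three limitations should be kept in mind. Our bounds count queries, and finding the centerpoints may take exponential time. The lower bound is proved only for deterministic algorithms and pointed contractions. Finally, we prove nothing about contractions of a connected space whose balls are not convex, so the question of \cite{HLSW} is not answered here for arbitrary metrics.

\section{Existence of Centerpoints}\label{sec:center}

A positive margin is unavoidable in Theorem \ref{thm:center}. The Hilbert cube $\{x\in\ell_2 : |x_j|\le2^{-j}\}$ contains small regular simplices of every dimension $n$. The uniform measure on the vertices of such a simplex has no $(\beta,0)$-centerpoint with $\beta>\frac1{n+1}$. The margin lets us ignore these tiny simplices.

\vspace*{.3cm}
What we need is that, at a fixed scale, $M$ looks like a complex of dimension $O(\log N)$. The principle that entropy bounds dimension goes back to Pontrjagin and Schnirelmann \cite{PS}, and a fixed-scale form of it is used by Lindenstrauss and Weiss \cite{LW}. We prove a version with explicit constants, using the exponential shifts of Miller, Peng and Xu \cite{MPX} and the order statistics estimate of \cite{MPVX}. Convexity plays no role in this step.

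\begin{lemma}\label{lem:partition}
Let $P$ be an $\eta$-net of $M$ with $N$ points, and define $k$ and $\delta$ by \eqref{eq:param}. There are continuous functions $\varphi_p:M\to[0,1]$, for $p\in P$, that sum to $1$ and satisfy the following for every $x\in M$.
\begin{enumerate}
\item[(i)] If $\varphi_p(x)>0$, then $d(x,p)\le\delta$.
\item[(ii)] At most $k$ of the values $\varphi_p(x)$ are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_p$, for $p\in P$, be independent exponential random variables with mean $\theta=3\rho\eta$. Define
\[
s_p(x)=E_p-d(x,p),\qquad s(x)=\max_{p\in P}s_p(x),\qquad \psi_p(x)=\max\{0,\;s_p(x)-s(x)+\eta\}.
\]
The functions $s_p$ and $s$ are $1$-Lipschitz, and $\sum_p\psi_p\ge\eta$. So the functions $\varphi_p=\psi_p/\sum_{p'}\psi_{p'}$ are continuous and sum to $1$. We show that (i) and (ii) hold together with positive probability.

\vspace*{.3cm}
Because $P$ is an $\eta$-net, $s(x)\ge-\eta$. Thus $\varphi_p(x)>0$ implies $d(x,p)<E_p+2\eta$. By a union bound, all $E_p$ are at most $\theta\ln(2N)$ with probability at least $\frac12$. In that event (i) holds.

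\vspace*{.3cm}
Property (ii) is automatic if $k\ge N$, so assume $k<N$. Call $q\in P$ \emph{crowded} if more than $k$ indices $p$ satisfy $s_p(q)>s(q)-3\eta$. Suppose $d(x,q)\le\eta$ and $\varphi_p(x)>0$. Then
\[
s_p(q)\ge s_p(x)-\eta>s(x)-2\eta\ge s(q)-3\eta .
\]
Hence (ii) holds if no point of $P$ is crowded.

\vspace*{.3cm}
Fix $q$. Let $T$ be the set of indices of the $k$ largest values $s_p(q)$, and let $\sigma$ be the next largest value. Condition on $T$ and on all $E_p$ with $p\notin T$. The variables $E_p$ with $p\in T$ are then independent exponentials, each conditioned on $E_p>\sigma+d(q,p)$. By memorylessness, each gap $s_p(q)-\sigma$ stochastically dominates an exponential with mean $\theta$. If $q$ is crowded, all $k$ gaps are less than $3\eta$. This has probability at most
\[
(1-e^{-3\eta/\theta})^k\le\rho^{-k}<\frac1{2N}.
\]
So some point of $P$ is crowded with probability less than $\frac12$, which completes the proof.
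\end{proof}

Next we extend the two-point interpolation $W$ to weighted families of points.

\begin{lemma}\label{lem:bary}
Suppose $M$ has convex balls, and let $y_1,\dots,y_N\in M$. Let $\Sigma_N$ be the simplex of probability vectors in $\mathbb{R}^N$. There is a continuous map $b:\Sigma_N\to M$ such that for all $w\in\Sigma_N$ and $z\in M$,
\[
d(z,b(w))\le\max\{d(z,y_i)\mid w_i>0\}.
\]
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. Let $b'$ be the map for $y_1,\dots,y_{N-1}$. Set $b(w)=y_N$ if $w_N=1$, and otherwise
\[
b(w)=W\Bigl(b'\Bigl(\frac{(w_1,\dots,w_{N-1})}{1-w_N}\Bigr),\,y_N,\,w_N\Bigr).
\]
This is continuous at $w_N=1$ because $W$ is uniformly continuous and $W(\cdot,y_N,1)\equiv y_N$. For $w_N=0$ the inequality is the one for $b'$. For $0<w_N<1$ it follows from the one for $b'$ and Definition \ref{def:convex}.
\end{proof}

Here is the plan for the main proof. If no net point is a centerpoint, then each has a challenger that nearly all of the mass prefers to it. We send a point $x$ to an average of the challengers of the net points near $x$, and take a fixed point of this map. Only $k$ challengers enter the average, so some $z$ prefers all of them to $x$. By convexity of balls, $z$ also prefers their average to $x$. That is absurd, since the average is $x$.

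\begin{proof}[Proof for Theorem \ref{thm:center}]
Suppose that no $p\in P$ is a $(\frac1k,\delta)$-centerpoint of $\mu$. For each $p\in P$, choose $y_p\in M$ with
\[
\mu\bigl(H_p^\delta(y_p)\bigr)>1-\tfrac1k .
\]
Let $b$ be the map of Lemma \ref{lem:bary} for the points $y_p$, and let $\varphi=(\varphi_p)_{p\in P}$ be given by Lemma \ref{lem:partition}. Then $\varphi\circ b$ is a continuous self-map of the simplex $\Sigma_N$. By Brouwer's theorem it has a fixed point $w$.

\vspace*{.3cm}
Put $x=b(w)$ and $I=\{p\in P\mid w_p>0\}$. Since $w=\varphi(x)$, we have $|I|\le k$, and $d(x,p)\le\delta$ for all $p\in I$. The complements of the sets $H_p^\delta(y_p)$, for $p\in I$, have total measure less than $1$. So these sets have a common point $z$, and
\[
d(z,x)\le\max_{p\in I}d(z,y_p)<\max_{p\in I}d(z,p)-\delta\le d(z,x).
\]
This is a contradiction.
\end{proof}

\section{Upper Bound on Needed Queries}\label{sec:queries}

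\begin{proof}[Proof for Theorem \ref{thm:queries}]
The algorithm keeps a set $S\subset P$ of candidates, initially $P$. In each round it queries a $(\frac1k,\delta)$-centerpoint $c$ of the uniform measure on $S$, which exists by Theorem \ref{thm:center}. If $d(c,f(c))\le(1-\lambda)\epsilon$, it returns $c$. Otherwise it replaces $S$ by $S\cap H_c^\delta(f(c))$.

\vspace*{.3cm}
By Lemma \ref{lem:cut}, the output is within $\epsilon$ of $z_*$, and a net point within $\eta$ of $z_*$ is never discarded. After $j$ unsuccessful rounds we therefore have
\[
1\le|S|\le N(1-\tfrac1k)^j .
\]
This forces $j\le k\ln N$. Sharpness was shown after Proposition \ref{prop:tight}.
\end{proof}

Taking $\rho$ large saves a logarithm when covering numbers grow polynomially.

\begin{corollary}\label{cor:poly}
Suppose $M$ has convex balls and $N(\eta)\le(R/\eta)^D$ for all $0<\eta\le\epsilon$, where $D\ge1$ and $R\ge2\epsilon$. Then
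\[
O\Bigl(D^2\log\frac{DR}{(1-\lambda)\epsilon}\Bigr)
\]
queries suffice to locate the fixed point of a pointed $\lambda$-contraction to within $\epsilon$.
\end{corollary}

\begin{proof}
Let $A=\frac{DR}{(1-\lambda)\epsilon}$, so that $A\ge2$ and $A\ge D$. Take $\rho=A$ and $\eta=RA^{-12}\le\epsilon$. Then $N\le A^{12D}$, $k\le12D+2$, and $\ln(2N)\le13A^2$. Hence
\[
\delta+2\eta\le\eta(4+39A^3)\le40RA^{-9}\le RA^{-2}.
\]
On the other hand, $(1-\lambda)\epsilon\ge R/A$ and $1-\lambda\ge2/A$, so $RA^{-2}\le\frac12(1-\lambda)^2\epsilon$. Theorem \ref{thm:queries} applies, and $k\ln N=O(D^2\log A)$.
\end{proof}

Nonexpansive maps can be handled too if $M$ has a conical bicombing $\sigma$ (see Appendix \ref{app:metric}). Fix $o\in M$, assume $\epsilon\le\operatorname{diam}M$, and let $t=\epsilon/(2\operatorname{diam}M)$. If $f$ is nonexpansive, then $g(x)=\sigma_{f(x),o}(t)$ is a $(1-t)$-contraction that differs from $f$ by at most $\epsilon/2$. Any $x$ within $\epsilon/4$ of the fixed point of $g$ satisfies $d(x,f(x))\le\epsilon$.

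\vspace*{.3cm}
We record three consequences, one linear, one nonlinear, and one infinite-dimensional.

\begin{itemize}
\item A convex body of diameter $R$ in any $n$-dimensional normed space has $N(\eta)\le(3R/\eta)^n$ for $\eta\le R$. So $O(n^2\log(nR/\epsilon))$ queries find a point moved at most $\epsilon\le R/2$ by a nonexpansive self-map.

\item The space of phylogenetic trees with $n$ leaves is CAT(0) and is a union of at most $(2n)^n$ orthants of dimension less than $n$ \cite{BHV}. The ball of radius $R$ about its origin has $N(\eta)\le(6nR/\eta)^n$ for $\eta\le R$. The same query bound therefore holds for nonexpansive self-maps of this ball.

\item Consider the functions on $[0,1]^m$ that extend holomorphically, with modulus at most $1$, to a fixed complex neighborhood. In the supremum norm they form a compact convex set with $\ln N(\eta)=O(\log^{m+1}(1/\eta))$ \cite{KT}. Put $A=2+\frac{1}{(1-\lambda)\epsilon}$, take $\rho=A$, and let $\eta$ be a suitable negative power of $A$. Then Theorem \ref{thm:queries} uses $O(\log^{2m+1}A)$ queries for any $\lambda$-contraction of this set.
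\end{itemize}

Our next application concerns a closed, convex, pointed cone $K\subset\mathbb{R}^n$ with nonempty interior. We write $x\le y$ when $y-x\in K$, and $d_H$ for Hilbert's projective metric. The conclusion $d_H(F(x),x)\le\epsilon$ means that $\alpha x\le F(x)\le e^\epsilon\alpha x$ for some $\alpha>0$.

\begin{corollary}\label{cor:cone}
Let $F:\operatorname{int}K\to\operatorname{int}K$ be order-preserving and homogeneous of degree one. Suppose $F$ has an eigenvector within $d_H$-distance $R\ge1$ of a given $u\in\operatorname{int}K$. For $0<\epsilon\le1$, a point $x$ with $d_H(F(x),x)\le\epsilon$ can be found with $O(n^2(R+\log(n/\epsilon)))$ evaluations of $F$.
\end{corollary}

\begin{proof}
Choose a linear functional $\ell$ that is positive on $K\setminus\{0\}$ and has $\ell(u)=1$. We work in the slice $\{\ell=1\}$, on which $f=F/\ell(F)$ is nonexpansive. Let $B$ be the closed ball of radius $r=6R$ about $u$. It is compact and has convex balls, and every $y\in B$ satisfies $e^{-r}u\le y\le e^ru$.

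\vspace*{.3cm}
We first bound the entropy. Consider the norm $\|v\|=\inf\{t\mid -tu\le v\le tu\}$, in which $B$ lies in a ball of radius $e^r$. If $y,y'\in B$ and $\|y-y'\|\le a$, then $y\le(1+ae^r)y'$ and vice versa, so $d_H(y,y')\le2ae^r$. The volume argument with $a=\frac12\eta e^{-r}$ gives $N(\eta)\le(5e^{2r}/\eta)^n$ for $\eta\le1$.

\vspace*{.3cm}
Next we introduce a damping. Let $s=\frac12\epsilon e^{-r}$ and $h(y)=(y+su)/(1+s)$. For $y\in B$ we have $y\le y+su\le(1+se^r)y$, so $d_H(h(y),y)\le\epsilon/2$.

For $y,y'\in B$, let $t\in[1,e^{2r}]$ be the least number with $y\le ty'$. Put $\kappa=e^r/(e^r+s)$. Since $(1-\kappa)y'\le(1-\kappa)e^ru=\kappa su$, we get
\[
y+su\le\bigl(1+\kappa(t-1)\bigr)(y'+su).
\]
The derivative of $\ln(1+\kappa(t-1))$ with respect to $\ln t$ is at most $1-(1-\kappa)/t$. Applying this also with $y$ and $y'$ exchanged shows that $h$ is a $\lambda$-contraction of $B$, where
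\[
\lambda=1-(1-\kappa)e^{-2r},\qquad \tfrac14\epsilon e^{-4r}\le1-\lambda\le\tfrac12 .
\]

Let $z$ be the given eigenvector, scaled to lie in the slice, and let $B'\subset B$ be the closed ball of radius $R$ about $z$. Then $f(B')\subset B'$. Also $h(B')\subset B'$, because $B'$ is convex and contains $u$. So $h\circ f$ has a fixed point $z_*\in B'$.

\vspace*{.3cm}
Define $G:B\to B$ by $G(x)=h(f(x))$ if $f(x)\in B$, and $G(x)=u$ otherwise. In the first case $d_H(G(x),z_*)\le\lambda\, d_H(x,z_*)$. In the second case $d_H(x,z)\ge d_H(f(x),z)>5R$, so $d_H(x,z_*)>4R\ge2\,d_H(u,z_*)$. Thus $G$ is a pointed $\lambda$-contraction.

Corollary \ref{cor:poly} now finds $x$ with $d_H(x,z_*)\le\epsilon/4$ using the stated number of queries. Finally,
\[
d_H(f(x),x)\le2\,d_H(x,z_*)+d_H(f(z_*),z_*)\le\epsilon .\qedhere
\]
\end{proof}

We turn to disconnected spaces. The proof is a binary search in the single-linkage clustering of the components. Unlike the arguments above, it uses the contraction inequality for all pairs of points.

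\begin{proof}[Proof for Theorem \ref{thm:components}]
The components are compact, so distinct components $C,C'$ are at positive distance $d(C,C')$. The continuous map $f$ sends each component $C$ into a component $F(C)$, and
\[
d(F(C),F(C'))\le\lambda\, d(C,C').
\]
Let $C_*$ be the component containing the fixed point.

\vspace*{.3cm}
For $t\ge0$, let $G_t$ be the graph joining components at distance at most $t$, and define $G_{<t}$ with strict inequality. A \emph{cluster} is the vertex set of a connected component of some $G_t$. Any two clusters are nested or disjoint. Given a cluster $A$ with at least two members, let $t$ be the least value for which $A$ is connected in $G_t$. The \emph{children} of $A$ are the connected components of $G_{<t}$ contained in $A$. They are smaller clusters that partition $A$.

\vspace*{.3cm}
By the displayed inequality, $F(A)$ lies in a single connected component of $G_{<t}$. If $C_*\in A$, that component is the child of $A$ containing $C_*$. If $C_*\notin A$, that component is disjoint from $A$. Indeed, otherwise it would be a child of $A$, and $f$ would preserve the compact union of the members of $A$ and have a fixed point there. So one query at any point of any member of $A$ tells us whether $C_*\in A$, and if so, which child contains it.

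\vspace*{.3cm}
Keep a set $S$ of candidates for $C_*$, initially all $m$ components. While $|S|\ge2$, choose a minimal cluster $A$ containing more than half of $S$. It has at least two members, and each child contains at most half of $S$. Either outcome of the query leaves at most $|S|/2$ candidates. Hence $\lfloor\log_2m\rfloor$ queries suffice.
\end{proof}

Consequently, Theorem \ref{thm:queries} extends to contractions of any space with $m$ components, each having convex balls, at a cost of $\lfloor\log_2m\rfloor$ further queries.

\vspace*{.3cm}
For pointed contractions, by contrast, convexity cannot simply be dropped. Take $2m$ points $a_i,z_i$, indexed by $i\in\mathbb{Z}/m$. For $i\ne j$ set $d(a_i,a_j)=1$ and $d(z_i,z_j)=2$, and for all $i,j$ set
\[
d(a_i,z_j)=1+\frac{(j-i)\bmod m}{m}.
\]
All nonzero distances lie in $[1,2]$, so this is a metric. Let $f_j$ send $a_j$ and $z_j$ to $z_j$. For $i\ne j$, let it send $a_i$ to $a_{i+1}$ and $z_i$ to $a_0$. Then $f_j$ is a pointed $(1-\frac1{2m})$-contraction with fixed point $z_j$. An adversary can answer so that each query excludes only one value of $j$. Hence $m-1$ queries are needed.

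\appendix
\section{Metric Overview}\label{app:metric}

We recall the facts that place our examples under Definition \ref{def:convex}.

\vspace*{.3cm}
A \emph{conical bicombing} assigns to each pair $x,y$ a constant-speed geodesic $\sigma_{x,y}:[0,1]\to M$ from $x$ to $y$, in such a way that
\[
d(\sigma_{x,y}(t),\sigma_{x',y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').
\]
The map $W(x,y,t)=\sigma_{x,y}(t)$ is then continuous. Taking $x'=y'=z$ shows that balls are convex. Straight segments give a conical bicombing on any convex subset of a normed space. Geodesics give one on CAT(0) and Busemann spaces, and every injective metric space has one. See \cite{DL} for these facts.

\vspace*{.3cm}
For $1\le p<\infty$, the probability measures on a compact metric space form a compact space under the $p$-Wasserstein distance. Mixing couplings shows that the $p$-th power of the distance to a fixed measure is convex along mixtures. So we may take $W(\mu,\nu,t)=(1-t)\mu+t\nu$.

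\vspace*{.3cm}
For $x,y$ in the interior of a cone $K$ as in Corollary \ref{cor:cone}, Hilbert's projective metric is
\[
d_H(x,y)=\ln\inf\{t\mid x\le ty\}+\ln\inf\{t\mid y\le tx\}.
\]
We use the following standard properties, for which see \cite{LN}.

\begin{itemize}
\item On a slice $\operatorname{int}K\cap\{\ell=1\}$, the function $d_H$ is a metric that induces the usual topology, and its closed balls are compact.

\item The set $\{y\mid d_H(y,z)\le t\}$ consists of those $y$ with $\alpha z\le y\le\alpha e^tz$ for some $\alpha>0$. It is therefore convex, and straight segments serve as $W$.

\item Maps that are order-preserving and homogeneous of degree one are nonexpansive for $d_H$.
\end{itemize}

\end{document}
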